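\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Pu}{\mathcal{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title[Isaacs equations with discontinuous coefficients]{Uniqueness for Isaacs Equations with Piecewise Lipschitz Coefficients via Removability of Interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider uniformly elliptic Bellman and Isaacs equations whose second order coefficients jump across a system of interfaces. For linear equations uniqueness holds if the coefficients are constant on polyhedra (Bass and Pardoux, 1987) and fails if they are only measurable (Nadirashvili, 1997). We prove the comparison principle for the nonlinear equations when the coefficients are Lipschitz on the cells of any semialgebraic partition. There is no restriction on the dimension, on the ellipticity ratio, or on the way the interfaces meet, and no convexity is assumed. It follows that all uniformly elliptic regularizations of a stochastic differential game in such a medium have the same limit value, and that checkerboard media homogenize. The proof uses the positive homogeneity of the principal part. An example shows that without it a discontinuity at one point can destroy uniqueness.
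\end{abstract}

\maketitle

\section{Introduction}
This paper studies the uniqueness of solutions of the Isaacs equation
\begin{equation}\label{eq}
F[u]:=\inf_{\beta\in\mathcal B}\sup_{\alpha\in\mathcal A}\big\{\tr(a^{\alpha\beta}(x)D^2u)+b^{\alpha\beta}(x)\cdot Du-c^{\alpha\beta}(x)u+f^{\alpha\beta}(x)\big\}=0
\end{equation}
in a bounded open set $\Omega\subset\R^n$, when the matrices $a^{\alpha\beta}$ are uniformly elliptic and discontinuous in $x$. Equations of this kind govern zero-sum stochastic differential games in media made of several materials. If $\mathcal B$ is a singleton they are the Bellman equations of stochastic control.

A solution is easy to produce: one smooths the coefficients and passes to the limit by the Krylov--Safonov estimates. The difficulty is to know whether the limit depends on the smoothing. For measurable coefficients and $n\ge3$ it can, already for linear equations \cite{Nad,Saf99}. On the other hand, Bass and Pardoux \cite{BP} proved uniqueness for linear diffusions with coefficients constant on finitely many polyhedra.

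Our first aim is the counterpart of their theorem for control problems and games. Our second aim is to allow variable coefficients and curved interfaces, which may be tangent to each other or form cusps. We begin with two model problems, and then describe the general result and the earlier work.

\subsection{A game in a composite medium}\label{sec:game}
Let $\Omega$ be covered by finitely many closed polyhedra $P_1,\dots,P_N$ with disjoint interiors, and let
\begin{equation}\label{model}
F(M,x)=\inf_{\beta}\sup_{\alpha}\big\{\tr(a_i^{\alpha\beta}M)+f_i^{\alpha\beta}\big\}\quad\text{for $x$ in the interior of }P_i,
\end{equation}
where $\lambda I\le a_i^{\alpha\beta}\le\Lambda I$, $\lambda>0$, and the $f_i^{\alpha\beta}$ are bounded. In the corresponding game the two players choose $\alpha_t$ and $\beta_t$, the state follows
\[
dX_t=\sqrt{2a_i^{\alpha_t\beta_t}}\,dW_t\qquad\text{while }X_t\in P_i,
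\]
and the payoff is the integral of $f$ up to the exit time from $\Omega$, plus a function $g$ of the exit point. For smooth data the Isaacs equation is solved by the upper or lower value of the game \cite{FS,Kov}.

\begin{cor}\label{cor:game}
Let $F$ be given by \eqref{model}, let $\Omega$ satisfy a uniform exterior sphere condition, and let $g\in C(\partial\Omega)$. Then

\noindent(i) the problem $F[u]=0$ in $\Omega$, $u=g$ on $\partial\Omega$, has exactly one $L^n$-viscosity solution $u\in C(\overline\Omega)$;

\noindent(ii) if $F_j$ are operators of the form \eqref{eq} with Lipschitz coefficients, which satisfy the bounds {\bf(A1)} below with common constants and converge to $F$ locally uniformly away from the faces of the polyhedra, then the solutions of the Dirichlet problems for $F_j$ converge uniformly to $u$.
\end{cor}

In (ii) nothing but the bounds is required near the faces. Thus the control of the diffusion in a thin layer around the interfaces is worth nothing to either player in the limit. This is not obvious: near an edge or a vertex the solution need only be H\"older continuous, and the process may return there infinitely often. The proof is given in Section \ref{sec:models}.

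\subsection{Homogenization of a checkerboard}\label{sec:check}
Let now $F$ be $\mathbb Z^n$-periodic in $x$, and of the form \eqref{model} in the unit cube.

\begin{cor}\label{cor:hom}
For each symmetric matrix $M$ there is exactly one constant $\overline F(M)$ such that
\begin{equation}\label{cell}
F(M+D^2\chi,x)=\overline F(M)\quad\text{in }\R^n
\end{equation}
has a periodic solution. The operator $\overline F$ is uniformly elliptic. If $\Omega$ and $g$ are as in Corollary \ref{cor:game}, the solutions of $F(D^2u^\varepsilon,x/\varepsilon)=0$ in $\Omega$, $u^\varepsilon=g$ on $\partial\Omega$, converge uniformly, as $\varepsilon\to0$, to the solution of $\overline F(D^2u)=0$ with the same boundary values.
\end{cor}

This is also proved in Section \ref{sec:models}.

\subsection{General Isaacs equations with interfaces}
Both corollaries follow from our main result, Theorem \ref{thm:main}. It states that \eqref{eq} satisfies the comparison principle if the coefficients are bounded and Lipschitz on each cell of a semialgebraic partition. The partition needs to be semialgebraic only locally and up to a smooth change of variables, and the coefficients may have arbitrary bounded singularities on a closed countable set. No transmission condition is imposed on the interfaces, beyond an extremal inequality of Pucci type.

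The proof removes the strata of the partition one at a time, starting from those of largest dimension. Suppose that a solution $u$ touches a subsolution $v$ at a point of a stratum $\Gamma$. By the Hopf lemma the gap $h$ between them grows at least linearly away from $\Gamma$. This is not yet a contradiction, since $u$ and $v$ may oscillate much more than that. However, the operator is positively homogeneous up to a bounded term, so $(1+\tau)u-\tau v$ satisfies an extremal inequality off $\Gamma$ for \emph{every} $\tau\ge0$. We use this family of inequalities to show that, along a sequence of scales, the distance of $u$ from affine functions is negligible with respect to $h$. Then $v$ has a ridge along $\Gamma$, which a subsolution cannot have. The variables tangent to $\Gamma$ are eliminated by a blow-up and a Liouville theorem.

For linear equations there are several uniqueness theorems besides \cite{BP}. Small sets of discontinuity, in particular countable ones, were treated by Cerutti, Escauriaza and Fabes \cite{CEF}, Krylov \cite{Kry92} and Safonov \cite{Saf94}; see also \cite{Kry04} and its references. For nonlinear equations with measurable coefficients the $L^p$-viscosity theory of \cite{CCKS,CKLS} gives existence, and there are a maximal and a minimal solution \cite{JS}. They coincide when a strong solution exists, for instance for convex operators with VMO coefficients \cite{Kry18}. Under Cordes conditions there is also a theory of strong solutions; see \cite{SS}, and \cite{ST} for homogenization. The closest nonlinear result is the comparison principle of Soria-Carro and Stinga \cite{SCS} for one flat interface. For first order equations, discontinuities along stratifications are the subject of the book \cite{BC}. We know of no earlier comparison principle for second order Bellman or Isaacs equations with arbitrary ellipticity ratio in which interfaces may meet at a vertex in dimension $n\ge3$.

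Some of our tools are borrowed. Lemma \ref{lem:point} adapts to a nonlinear setting the study of the quotient of two solutions in a punctured ball, which underlies the linear results on isolated discontinuities \cite{CEF}. Multiples of solutions of homogeneous operators are compared near a singularity in \cite{ASS}. Lemma \ref{lem:liou} is the argument with incremental quotients of \cite[\S5.3]{CC}. Parabolic equations are not treated here.

In Section \ref{sec:setting} we list the assumptions, state the main theorem, and reformulate comparison as a local property. Section \ref{sec:rem} contains the removability theorem for an affine subspace. In Section \ref{sec:comp} we prove the main theorem, give the counterexample for non-homogeneous operators, and return to the model problems.

\section{The Isaacs equation with discontinuous coefficients}\label{sec:setting}

\subsection{The operator}
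The sets $\mathcal A$ and $\mathcal B$ are arbitrary, and we allow $\sup\inf$ in place of $\inf\sup$ in \eqref{eq}. Our class of operators is then invariant under $F[u]\mapsto-F[-u]$. The coefficients are defined in $\Omega\setminus\Sigma$, where $\Sigma$ is relatively closed and Lebesgue null. All bounds and moduli of continuity are meant to be uniform in $(\alpha,\beta)$.

\smallskip
\noindent\textit{Assumptions} {\bf(A)}:
\begin{enumerate}[label=\textbf{(A\arabic*)}]
\item There are $0<\lambda\le\Lambda$ and $B\ge0$ such that $a^{\alpha\beta}$ is symmetric and
\[
\lambda I\le a^{\alpha\beta}\le\Lambda I,\qquad |b^{\alpha\beta}|\le B,\qquad 0\le c^{\alpha\beta}\le B,\qquad|f^{\alpha\beta}|\le B .
\]
\item On compact subsets of $\Omega\setminus\Sigma$ the coefficients $a^{\alpha\beta},b^{\alpha\beta}$ are Lipschitz, and $c^{\alpha\beta},f^{\alpha\beta}$ are uniformly continuous.
\end{enumerate}

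\noindent\textit{Assumption} {\bf(B)}: There is a closed semialgebraic set $Z\supset\Sigma$ with empty interior such that $a^{\alpha\beta}$ is uniformly continuous on each connected component of $\Omega\setminus Z$.

\smallskip
Recall that a semialgebraic set is a finite union of sets defined by finitely many polynomial equations and inequalities. A $C^3$ change of variables $\Psi$ replaces $a$ by $D\Psi\,a\,D\Psi^\top$ and $b_i$ by $b\cdot D\Psi_i+\tr(aD^2\Psi_i)$, so it preserves {\bf(A)} locally. The following condition is weaker than {\bf(B)}.

\smallskip
\noindent\textit{Assumption} {\bf(B')}: Outside a relatively closed countable set, each point of $\Omega$ has a neighbourhood that is mapped by a $C^3$ diffeomorphism onto a ball in which the transformed operator satisfies {\bf(B)}.

\subsection{Solutions and the comparison principle}
We write $\M^+(M)$ and $\M^-(M)$ for the supremum and the infimum of $\tr(aM)$ over $\lambda I\le a\le\Lambda I$, in any dimension, and
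\[
\Pu^\pm[u]:=\M^\pm(D^2u)\pm B|Du| .
\]
Differential inequalities are understood in the viscosity sense. We denote by $S$ the class of continuous functions with $\M^-(D^2u)\le0\le\M^+(D^2u)$.

\begin{defn}\label{def:sol}
Let $O\subset\Omega$ be open and $k\in\R$. A function $v\in C(O)$ is a \emph{subsolution} of $F=k$ in $O$ if $F[v]\ge k$ in $O\setminus\Sigma$ and, near each point of $O$,
\begin{equation}\label{interface}
\Pu^+[v]\ge-K
\end{equation}
for some $K$ and some choice of the constants $\lambda,\Lambda,B$ in $\Pu^+$, not necessarily those of {\bf(A1)}. \emph{Supersolutions} are defined symmetrically, and a \emph{solution} is both.
\end{defn}

\begin{rem}\label{rem:notions}
Condition \eqref{interface} is all that we ask on $\Sigma$. It holds for $L^p$-viscosity subsolutions \cite{CCKS}, since $C^2$ functions are among their test functions. It also holds for continuous subsolutions in the sense of Ishii, defined by the semicontinuous envelopes of $F$. So Theorem \ref{thm:main} applies to both notions. Observe also that a subsolution remains such if $\Sigma$ is enlarged.
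\end{rem}

\begin{thm}\label{thm:main}
Assume {\bf(A)} and {\bf(B')}. Let $v,w\in C(\overline\Omega)$ be a subsolution and a supersolution of \eqref{eq} in $\Omega$. If $v\le w$ on $\partial\Omega$, then $v\le w$ in $\Omega$.
\end{thm}

The zero order term will be absorbed in $f$ at the end of the proof. Until then we assume $c^{\alpha\beta}\equiv0$. The structure of $F$ then gives the inequality
\begin{equation}\label{hom}
\big|F[\tau u]-\tau F[u]\big|\le B|1-\tau|\qquad\text{for all }\tau\ge0,\ u\in C^2 .
\end{equation}

We will use the following estimates; see \cite[Chapter 4]{CC}, and \cite{Tru,KS} for the gradient terms. Here $r\le1$, $\|g\|_{p,D}:=(|D|^{-1}\int_D|g|^p)^{1/p}$, and the constants $p>0$, $\kappa\in(0,1)$ and $C$ depend only on the dimension and on $\lambda,\Lambda,B$.
\begin{enumerate}[label=\textbf{(E\arabic*)}]
\item If $g\ge0$ and $\Pu^-[g]\le K$ in $B_{2r}$, then $\|g\|_{p,B_r}\le C(\inf_{B_r}g+r^2K)$.
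\item If $\M^+(D^2g)\ge0$ in $B_r$, then $\sup_{B_{r/2}}g\le C\|g^+\|_{p,B_r}$.
\item If $\Pu^+[g]\ge-K$ and $\Pu^-[g]\le K$ in $B_{2r}$, then
\[
r^\kappa[g]_{C^\kappa(B_r)}\le C\big(\sup\nolimits_{B_{2r}}|g|+r^2K\big).
\]
Nonnegative functions of $S$ satisfy the Harnack inequality.
\end{enumerate}
For $B=K=0$ these estimates hold for all $r>0$, and {\bf(E1)} extends to bounded lower semicontinuous $g$ by inf-convolution. We take $1/\kappa\notin\mathbb N$ and fix $\gamma\in(0,\kappa)$.

Finally, $\psi(x):=-e^{Lx_1}$ satisfies $\Pu^+[\psi]<0$ for $L>B/\lambda$. Hence the inequality $\Pu^+\ge0$ obeys the maximum principle in bounded open sets.

\subsection{The difference property and limit solutions}
We say that $F$ has \emph{property} (D) in an open set $O$ if, whenever $v$ is a subsolution of $F=k_1$ and $w$ is a supersolution of $F=k_2$ in an open subset of $O$, then in that subset
\begin{equation}\label{D}
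\Pu^+[v-w]\ge k_1-k_2 .
\end{equation}
Here $\Pu^+$ has the constants of {\bf(A1)}. This property is local, so there is a largest open set in which it holds. We call $\mathcal N(F)$ its complement in $\Omega$.

\begin{lem}\label{lem:base}
Assume {\bf(A)}. Then $\mathcal N(F)\subset\Sigma$.
\end{lem}

\begin{proof}
This is the usual doubling of variables \cite[Theorem 3.2 and Example 3.6]{CIL}. Let $v-w-\phi$ have a strict local maximum at $x_0\notin\Sigma$, and maximize $v(x)-w(z)-\phi(x)-|x-z|^2/2\varepsilon$. We get points $x,z\to x_0$ with $|x-z|^2/\varepsilon\to0$, and matrices $X,Y$ such that, for $q=(x-z)/\varepsilon$,
\[
F(X+D^2\phi(x),q+D\phi(x),x)\ge k_1,\qquad F(Y,q,z)\le k_2 .
\]
Since $\sqrt{a^{\alpha\beta}}$ and $b^{\alpha\beta}$ are Lipschitz near $x_0$, we also have $F(X,q,x)-F(Y,q,z)\le C|x-z|^2/\varepsilon+o(1)$. Therefore $\Pu^+[\phi](x_0)\ge k_1-k_2$.
\end{proof}

Let $D\Subset\Omega$ be a ball, $g\in C(\partial D)$ and $k\in\R$. Let $F^\varepsilon$ be obtained by mollifying the coefficients of $F$ in $x$. By Perron's method the problem $F^\varepsilon[u^\varepsilon]=k$ in $D$, $u^\varepsilon=g$ on $\partial D$, has a unique solution. The $u^\varepsilon$ are bounded and equicontinuous in $\overline D$, by {\bf(E3)} and the standard barriers. We call \emph{limit solution} any uniform limit $u$ of the $u^\varepsilon$ along a sequence $\varepsilon\to0$. By stability, $u$ is a solution of $F=k$ and
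\begin{equation}\label{both}
\Pu^+[u]\ge-K,\qquad\Pu^-[u]\le K\qquad\text{in }D,\qquad K=B+|k| .
\end{equation}

\begin{lem}\label{lem:equiv}
Assume {\bf(A)}. Property {\rm(D)} holds in $O$ if and only if the following is true. For each ball $D\Subset O$ and each limit solution $u$ of $F=k$ in $D$, we have $v\le u\le w$ for all subsolutions $v$ and supersolutions $w$ of $F=k$ that belong to $C(\overline D)$ and equal $u$ on $\partial D$.

In particular, {\rm(D)} does not depend on the choice of the constants in {\bf(A1)}, and it is invariant under $C^3$ changes of variables.
\end{lem}

\begin{proof}
By the maximum principle, (D) implies comparison in every open set $O'\Subset O$. This gives the necessity.

Conversely, suppose that \eqref{D} fails. Then there are $\phi\in C^2$ and a small ball $D$, centred at some $x_0$, such that $v-w=\phi$ at $x_0$, $v-w<\phi$ on $\partial D$, and $\Pu^+[\phi]<k_1-k_2$ in $D$. Let $u_1,u_2$ be limit solutions for the data $(v,k_1)$ and $(w,k_2)$, obtained along the same sequence. Lemma \ref{lem:base} for $F^\varepsilon$ gives, in the limit, $\Pu^+[u_1-u_2]\ge k_1-k_2$. By hypothesis $u_1-u_2\ge v-w$ in $D$, with equality on $\partial D$. So $u_1-u_2-\phi$ has an interior maximum, a contradiction.

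The last assertion follows because comparison in bounded open sets is invariant under changes of variables and does not involve the constants.
\end{proof}

\section{Removability of an affine subspace}\label{sec:rem}
In this section $1\le d\le n$, we write $x=(x',y)\in\R^d\times\R^{n-d}$, and $\Gamma:=\{x'=0\}$. If $d=n$ the variable $y$ is absent and $\Gamma=\{0\}$.

\subsection{Two lemmas on the extremal operators}

\begin{lem}\label{lem:liou}
Let $U\in C(\R^n)$ satisfy $|U|\le CR^{1+\gamma}$ in $B_R$ for all $R\ge1$. If $g_e:=U(\cdot+e)-U$ belongs to $S$ for all $e\in\Gamma$, then $U$ is the sum of a function of $x'$ and a linear function of $y$.
\end{lem}

\begin{proof}
For $\sigma\in[0,1]$ consider the estimate
\begin{equation}\label{sigma}
\sup\nolimits_{B_R}|g_e|\le C(|e|/R)^\sigma R^{1+\gamma}\qquad\text{for }R\ge1,\ e\in\Gamma,\ |e|\le R .
\end{equation}
It holds for $\sigma=0$. If it holds for $\sigma$, then {\bf(E3)} gives
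\[
|g_{2e}-2g_e|=|g_e(\cdot+e)-g_e|\le C(|e|/R)^{\sigma+\kappa}R^{1+\gamma}\quad\text{in }B_R .
\]
Choose $J$ with $R/2<2^J|e|\le R$ and write
\[
g_e=2^{-J}g_{2^Je}-\sum_{j=0}^{J-1}2^{-j-1}\big(g_{2^{j+1}e}-2g_{2^je}\big).
\]
This proves \eqref{sigma} with exponent $\min\{1,\sigma+\kappa\}$, provided $\sigma+\kappa\ne1$. After finitely many steps we reach $\sigma=1$. Then $[g_e]_{C^\kappa(B_R)}\le C|e|R^{\gamma-\kappa}\to0$ as $R\to\infty$. So $g_e$ is a constant, which is additive and continuous in $e$, hence linear.
\end{proof}

The next lemma is set in $\R^d$, with $A_s:=\{s\le|x'|\le3s\}$.

\begin{lem}\label{lem:point}
Let $d\ge2$, $U\in S$ in $B_\rho\subset\R^d$, and $U(0)=0$. Let $H$ be bounded, lower semicontinuous and positive in $B_\rho\setminus\{0\}$. Assume that
\[
\M^-\big(D^2(tH+U)\big)\le0\quad\text{in }B_\rho\setminus\{0\},\qquad\text{for all }t>0 .
\]
Then $\sup_{B_s}|U|=o(\inf_{A_s}H)$ as $s\to0$.
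\end{lem}

\begin{proof}
Dividing by $t$ and letting $t\to\infty$ we get $\M^-(D^2H)\le0$ in the punctured ball. Set
\[
Q(s):=\sup_{0<|x'|\le s}U^-/H .
\]
If $tH+U\ge0$ on $\partial B_s$, the same holds in $B_s\setminus\{0\}$ by the minimum principle, because $H>0$ and $U(0)=0$. So $Q(s)$ is finite and equals the supremum of $U^-/H$ on $\partial B_s$.

Fix $s<\rho/8$ and put $Q:=Q(8s)$, $\mu:=\inf_{A_s}H$. The constants below do not depend on $s$. Annuli are connected, so {\bf(E1)} along chains of balls gives $\|H\|_{p,B_{5s}\setminus B_{s}}\le C\mu$. Since $U^-\le QH$, estimate {\bf(E2)} yields $U^-\le CQ\mu$ on $\partial B_{4s}$, and therefore in $B_{4s}$. From $U(0)=0$ and the Harnack inequality we obtain
\begin{equation}\label{Ubound}
|U|\le C_1Q\mu\quad\text{in }B_{3s}.
\end{equation}
It remains to show that $Q(s)\to0$, and we may assume $Q>0$.

By the maximum principle there is $z\in\partial B_{2s}$ with $U(z)\ge0$. By \eqref{Ubound} and {\bf(E3)}, $U\ge-Q\mu/2$ in a ball $B_{cs}(z)\subset A_s$. The function $QH+U$ is a nonnegative supersolution in $B_{8s}\setminus\{0\}$, and it is at least $Q\mu/2$ in $B_{cs}(z)$. Using {\bf(E1)} again we get $QH+U\ge c_1Q\mu$ on $\partial B_s$. At the points of this sphere where $U<0$, \eqref{Ubound} gives
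\[
QH\ge U^-+c_1Q\mu\ge(1+c_1/C_1)\,U^- .
\]
Hence $Q(s)\le(1+c_1/C_1)^{-1}Q(8s)$. Since $Q$ is monotone, $Q(s)\to0$.
\end{proof}

\subsection{Flat solutions cannot be touched}
Let $u$ satisfy \eqref{both} near a point $x_0\in\Gamma$. A \emph{blow-up} of $u$ at $x_0$ is a locally uniform limit $U$ in $\R^n$ of functions
\begin{equation}\label{blow}
u_j(x):=\frac{(u-\ell_j)(x_0+r_jx)}{E_j},
\end{equation}
where the $\ell_j$ are affine and
\begin{equation}\label{blow2}
r_j\to0,\qquad r_j|D\ell_j|\to0,\qquad\inf_jE_j/r_j>0 .
\end{equation}
These conditions imply
\begin{equation}\label{small}
r_j^2(1+|D\ell_j|)/E_j\to0 .
\end{equation}
So the lower order terms in \eqref{both} disappear under the rescaling, and $U\in S$. We say that $u$ is \emph{flat} at $x_0$ if $U(\cdot+e)-U\in S$ for every blow-up $U$ and every $e\in\Gamma$. For $d=n$ this condition is empty.

\begin{prop}\label{prop:core}
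Assume {\bf(A)}, and that {\rm(D)} holds in $B_\rho\setminus\Gamma$. Let $v$ be a subsolution and $u$ a solution of $F=k$ in $B_\rho$. Assume that $u$ satisfies \eqref{both} and is flat at $0$. If $\phi\in C^2$ and $\Pu^+[\phi]<0$ in $B_\rho$, then $h:=u-v+\phi$ does not have a strict local minimum at $0$.
\end{prop}

\begin{proof}
Suppose it does. Adding a constant to $\phi$ and decreasing $\rho\le1$, we may assume that $h(0)=0$, that $h>0$ elsewhere in $\overline B_\rho$, and that \eqref{interface} holds in $B_\rho$.

\smallskip
\emph{Step 1. Differential inequalities off $\Gamma$.}
Property (D) gives $\Pu^-[h]\le0$ in $B_\rho\setminus\Gamma$. By \eqref{hom}, for $\tau\ge0$ the function $\tau v$ is a subsolution of $F=\tau k-B|1-\tau|$, and $(1+\tau)u$ is a supersolution of $F=(1+\tau)k+B\tau$. We apply (D) to this pair and add $\tau\phi$, to get
\begin{equation}\label{family}
\Pu^-[u+\tau h]\le C(1+\tau)\quad\text{in }B_\rho\setminus\Gamma,\qquad\text{for all }\tau\ge0 .
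\end{equation}

\smallskip
\emph{Step 2. The growth of $h$.}
For $r\le\rho/10$ set
\[
T_r:=\{r\le|x'|\le3r,\ |y|\le2r\},\qquad m(r):=\min_{T_r}h>0 .
\]
Let $\xi\in\R^d$ be a unit vector, $|y|\le r$, and $z:=(2r\xi,y)$. Then $B_r(z)\subset T_r$ and $B_{2r}(z)\subset B_\rho\setminus\Gamma$. In the annulus between these balls we compare $h$ with a multiple of the Hopf barrier $e^{-L|x-z|^2/r^2}-e^{-4L}$, with $L$ large. On the segment joining $(0,y)$ to $(r\xi,y)$ this yields
\begin{equation}\label{hopf}
h(x',y)\ge c_0\,m(r)\,|x'|/r\qquad\text{for }|x'|\le r,\ |y|\le r,
\end{equation}
with $c_0>0$ independent of $r$. Therefore
\begin{equation}\label{mgrow}
m(s)\ge c_0\,(s/r)\,m(r)\qquad\text{for }s\le r/3 .
\end{equation}
In particular $m(s)\ge cs$ for small $s$.

\smallskip
\emph{Step 3. The oscillation of $u$ is at least comparable to $m$.}
For a function $g$ let $\omega_g(r):=\min\sup_{B_r}|g-\ell|$, the minimum being over affine $\ell$. Let $\ell_r$ be a minimizer for $g=u$. Then $r|D\ell_r|\le\osc_{B_r}u\to0$ as $r\to0$. Define
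\[
E(r):=\sup_{r\le s\le\rho}(r/s)^{1+\gamma}\omega_u(s).
\]
We claim that
\begin{equation}\label{ratio}
\liminf_{r\to0}E(r)/m(r)>0 .
\end{equation}
Indeed, consider $g:=\ell_{10r}+\phi-v+\omega_u(10r)$. In $B_{10r}$ we have $g\ge h\ge0$, and $g(0)\le2\omega_u(10r)$. By \eqref{interface}, with the constants appearing there, $\Pu^-[g]\le C(1+|D\ell_{10r}|)$ in the whole of $B_{10r}$, including $\Gamma$. Since $g\ge m(r)$ on $T_r\subset B_{5r}$, estimate {\bf(E1)} gives
\[
m(r)\le C\omega_u(10r)+Cr^2(1+|D\ell_{10r}|)\le CE(r)+o(r).
\]
As $m(r)\ge cr$, the claim follows.

\smallskip
\emph{Step 4. Blow-up.}
By \eqref{ratio}, for large $j$ the infimum of $E/m$ on $(0,1/j]$ is positive. So we can choose $r_j\to0$ such that
\begin{equation}\label{choice}
\frac{m(\theta r_j)}{m(r_j)}\le2\,\frac{E(\theta r_j)}{E(r_j)}\qquad\text{for all }\theta\in(0,1].
\end{equation}
Define $u_j$ by \eqref{blow} with $\ell_j:=\ell_{r_j}$ and $E_j:=E(r_j)$. Conditions \eqref{blow2} hold by Steps 2 and 3. We have $\omega_u(2^ir_j)\le2^{i(1+\gamma)}E_j$. Summing the differences $\ell_{2^{i+1}r_j}-\ell_{2^ir_j}$, we get $|u_j|\le CR^{1+\gamma}$ in $B_R$ for $1\le R\le\rho/2r_j$. By {\bf(E3)} and \eqref{small}, a subsequence converges to a blow-up $U$. From now on we stay on this subsequence. By flatness and Lemma \ref{lem:liou},
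\[
U(x',y)=\bar U(x')+\text{an affine function},\qquad\bar U(0)=0,
\]
and $\bar U\in S$ in $\R^d$.

Let $h_j(x):=h(r_jx)/m(r_j)$, and let $H$ be the lower relaxed limit of $\min\{h_j,1\}$, that is,
\[
H(x):=\liminf_{j\to\infty,\ z\to x}\min\{h_j(z),1\}.
\]
Then $H$ is lower semicontinuous and $0\le H\le1$. By \eqref{hopf}, $H\ge c|x'|$ for $|x'|<1$, $|y|<1$.

Fix $t>0$ and put $\tau_j:=tE_j/m(r_j)$. Then $th_j+u_j$ is the rescaling \eqref{blow} of $u+\tau_jh$. By \eqref{family} it satisfies, off $\Gamma$,
\[
\M^-\big(D^2(th_j+u_j)\big)-Br_j|D(th_j+u_j)|\le C\,\frac{r_j^2(1+|D\ell_j|)}{E_j}+Ct\,\frac{r_j^2}{m(r_j)} .
\]
The right-hand side tends to $0$. The function $t+u_j$ satisfies an inequality of the same kind, and so does the minimum of the two. In the limit
\begin{equation}\label{limfam}
\M^-\big(D^2(tH+\bar U)\big)\le0\quad\text{in }\R^n\setminus\Gamma,\qquad\text{for all }t>0 .
\end{equation}

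Next set $\nu(\theta):=\liminf_jm(\theta r_j)/m(r_j)$. By \eqref{mgrow},
\begin{equation}\label{nulow}
\nu(\theta)\ge c_0\theta,\qquad\nu(\theta)\ge c_0\frac{\theta}{3s}\,\nu(3s)\qquad\text{for }\theta\le s\le1/3 .
\end{equation}
On the other hand, $E(\theta r_j)$ is the maximum of $\theta^{1+\gamma}E_j$ and of the numbers $(\theta/s)^{1+\gamma}\omega_u(sr_j)$, $\theta\le s\le1$. So \eqref{choice} gives
\begin{equation}\label{nuup}
\nu(\theta)\le2\max\Big\{\theta^{1+\gamma},\ \sup_{\theta\le s\le1}(\theta/s)^{1+\gamma}\omega_U(s)\Big\},
\end{equation}
where $\omega_U(s)\le1$ for $s\le1$.

\smallskip
\emph{Step 5. Elimination of $y$.}
We claim that
\begin{equation}\label{claim}
\omega_U(s)=o(\nu(3s))\quad\text{as }s\to0 .
\end{equation}
If $d=1$, then $\bar U\in S$ is affine and $\omega_U=0$. Let $d\ge2$ and define
\[
\bar H(x'):=\min_y\big\{H(x',y)+2|y|^2\big\}.
\]
Since $0\le H\le1$, the minimum is attained where $|y|<1$. So $\bar H$ is bounded, lower semicontinuous, and $\bar H\ge c|x'|$ for $|x'|<1$.

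Suppose that $\zeta$ touches $t\bar H+\bar U$ from below at $x'_0\ne0$, and let $y_0$ be a corresponding minimizer. Then $\zeta(x')-2t|y|^2$ touches $tH+\bar U$ from below at $(x'_0,y_0)$. By \eqref{limfam}, $\M^-(D^2\zeta(x_0'))\le4t\Lambda n$. It follows that $\bar U$ and $\bar H-(2\Lambda n/\lambda)|x'|^2$ satisfy the assumptions of Lemma \ref{lem:point} in a small ball. Thus $\sup_{B_s}|\bar U|=o(\inf_{A_s}\bar H)$.

The definitions of $H$ and $\nu$ give $\min_{T_s}H\le\nu(s)$. Hence $\inf_{A_s}\bar H\le\nu(s)+8s^2\le C\nu(s)$, by \eqref{nulow}. Since $\omega_U(s)\le\sup_{B_{3s}}|\bar U|$, claim \eqref{claim} is proved.

\smallskip
\emph{Step 6. Conclusion.}
Choose $s_0\le1/3$ such that $\omega_U(s)\le(c_0/12)\,\nu(3s)$ for $s\le s_0$. For $\theta\le s\le s_0$, \eqref{nulow} gives $(\theta/s)^{1+\gamma}\omega_U(s)\le\nu(\theta)/4$. Then \eqref{nuup} becomes
\[
\nu(\theta)\le\max\big\{\nu(\theta)/2,\ 2(\theta/s_0)^{1+\gamma}\big\}\qquad\text{for }\theta\le s_0 .
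\]
We have $0<\nu(\theta)<\infty$, so $\nu(\theta)\le2(\theta/s_0)^{1+\gamma}$. For small $\theta$ this contradicts $\nu(\theta)\ge c_0\theta$.
\end{proof}

\begin{thm}\label{thm:rem}
Assume {\bf(A)}, and that {\rm(D)} holds in $O\setminus\Gamma$. If every limit solution in a ball $D\Subset O$ is flat at all points of $\Gamma\cap D$, then {\rm(D)} holds in $O$. In particular, $\mathcal N(F)$ has no isolated points.
\end{thm}

\begin{proof}
We check the condition of Lemma \ref{lem:equiv}. Suppose that $\max_{\overline D}(v-u)>0$. With $\psi=-e^{Lx_1}$ as above and $\delta>0$ small, $v-u-\delta\psi$ has a maximum at some $x_0\in D$. Since $\Pu^+[\delta\psi]<0$ and (D) holds off $\Gamma$, we have $x_0\in\Gamma$. Then $\phi:=\delta\psi+|x-x_0|^4$ contradicts Proposition \ref{prop:core} in a small ball centred at $x_0$. The inequality $u\le w$ follows by considering the operator $-F[-\,\cdot\,]$. The last statement is the case $d=n$.
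\end{proof}

\section{The comparison principle}\label{sec:comp}

\subsection{Tangent operators}
We need the following facts on semialgebraic sets \cite{BCR,vdD}.
\begin{enumerate}[label=\textbf{(G\arabic*)}]
\item If $Y\neq\emptyset$, then $\overline Y$ is semialgebraic and $\dim(\overline Y\setminus Y)<\dim Y$.
\item If $Y\subset\R^d\times\R^{l}$ and $\dim Y<d+l$, then the points $y\in\R^l$ whose fibre in $Y$ has nonempty interior form a semialgebraic set of dimension less than $l$.
\item A set of dimension at most $l$ is the union of a semialgebraic set of dimension less than $l$ and of finitely many disjoint graphs of $C^3$ semialgebraic maps, each defined on an open subset of a coordinate $l$-plane.
\end{enumerate}

\begin{lem}\label{lem:tangent}
Let $1\le d<n$ and let $Z\subset\R^d\times\R^{n-d}$ be semialgebraic with empty interior. For all $y_0$ outside a semialgebraic set of dimension less than $n-d$, there is a closed semialgebraic cone $Z_0\subset\R^d$ with empty interior and with the following property. For each $\xi_0\notin Z_0$ there is $\delta>0$ such that
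\begin{equation}\label{sector}
\{(r\xi,y):\ 0<r<\delta,\ |\xi-\xi_0|<\delta,\ |y-y_0|<\delta\}\cap Z=\emptyset .
\end{equation}
\end{lem}

\begin{proof}
The set $\widetilde Z:=\{(r,\xi,y):r>0,\ (r\xi,y)\in Z\}$ has dimension at most $n$. Let $Z^*$ be the closed set of all $(\xi,y)$ such that $(0,\xi,y)$ lies in the closure of $\widetilde Z$. By {\bf(G1)}, $\dim Z^*<n$. By {\bf(G2)}, the set $Z_0:=\{\xi:(\xi,y_0)\in Z^*\}\cup\{0\}$ has empty interior for all $y_0$ as in the statement. It is a cone, and \eqref{sector} follows from the definition of $Z^*$.
\end{proof}

We call such points $(0,y_0)$ \emph{generic}. Suppose that $F$ satisfies {\bf(A)} and {\bf(B)}, with this set $Z$, near a generic point. The set in braces in \eqref{sector} is connected, so for small $\delta$ it lies in one cell, where $a^{\alpha\beta}$ is uniformly continuous. Therefore
\begin{equation}\label{a0}
a^{\alpha\beta}(rx',y_0+ry)\to a_0^{\alpha\beta}(x')\quad\text{as }r\to0,
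\end{equation}
locally uniformly outside $\Sigma_0:=Z_0\times\R^{n-d}$, and uniformly in $(\alpha,\beta)$. The limit is locally constant outside $\Sigma_0$. The \emph{tangent operator}
\[
F_0[u]:=\inf_\beta\sup_\alpha\tr\big(a_0^{\alpha\beta}(x')D^2u\big)
\]
satisfies {\bf(A)} with $B=0$, and {\bf(B)}, in every ball. It is invariant under dilations and under translations along $\Gamma$.

\subsection{Induction on the codimension}

\begin{thm}\label{thm:D}
Assume {\bf(A)}, {\bf(B')} and $c^{\alpha\beta}\equiv0$. Then {\rm(D)} holds in $\Omega$.
\end{thm}

\begin{proof}
We first consider operators that satisfy {\bf(A)} and {\bf(B)} in a ball. By Remark \ref{rem:notions} we may take $\Sigma=\Omega\cap Z$. We prove the following statement for $d=0,\dots,n$, by induction.
\begin{center}
$(S_d)$\quad For all such $F$, $\mathcal N(F)$ lies in a semialgebraic set of dimension less than $n-d$.
\end{center}
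Statement $(S_0)$ is Lemma \ref{lem:base}, and $(S_n)$ says that $\mathcal N(F)$ is empty. If $(S_{n-1})$ holds, then $\mathcal N(F)$ is finite, hence empty by Theorem \ref{thm:rem}. So let $1\le d<n$ and assume $(S_{d-1})$.

\smallskip
\emph{Step 1. Tangent operators along a subspace $\Gamma$ of codimension $d$ have property {\rm(D)} in $\R^n$.}
The set $\mathcal N(F_0)$ is invariant under dilations and under translations along $\Gamma$. If it contained a point outside $\Gamma$, it would contain a half-space of dimension $n-d+1$, contrary to $(S_{d-1})$. So (D) holds off $\Gamma$.

The mollified operators $F_0^\varepsilon$ are also invariant under translations along $\Gamma$. By Lemma \ref{lem:base}, their solutions satisfy $u^\varepsilon(\cdot+e)-u^\varepsilon\in S$ for $e\in\Gamma$, wherever this difference is defined. The same is then true for limit solutions and for their blow-ups. Hence limit solutions of $F_0$ are flat, and Theorem \ref{thm:rem} applies.

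\smallskip
\emph{Step 2. General operators.}
By $(S_{d-1})$, $\mathcal N(F)\subset Y$ with $Y$ semialgebraic and $\dim Y\le n-d$. By {\bf(G3)}, $Y$ is the union of a set $Y_0$ of smaller dimension and of disjoint graphs $\Gamma_1,\dots,\Gamma_N$. After a permutation of the coordinates, $\Gamma_i=\{x'=\varphi_i(y)\}$, and it is flattened by the semialgebraic $C^3$ diffeomorphism $(x',y)\mapsto(x'-\varphi_i(y),y)$. Let $Y_i\subset\Gamma_i$ be the set of the points that are not generic in these coordinates. Let $Y'$ be the closure of
\[
Y_0\cup\bigcup_iY_i\cup\bigcup_i(\overline{\Gamma_i}\setminus\Gamma_i).
\]
Then $\dim Y'<n-d$, by {\bf(G1)} and Lemma \ref{lem:tangent}. We show that $\mathcal N(F)\subset Y'$.

Near a point of $\Omega\cap Y\setminus Y'$ the set $Y$ coincides with one graph, all of whose nearby points are generic. By Lemma \ref{lem:equiv} we may assume that this graph is $\Gamma$. Then (D) holds off $\Gamma$ near that point.

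Let $u$ be a limit solution of $F=k$, and let $U$ be a blow-up of $u$ at a generic point $x_0\in\Gamma$. Outside the rescaled set $\Sigma$, the functions \eqref{blow} solve
\[
\inf_\beta\sup_\alpha\Big\{\tr(a^{\alpha\beta}D^2u_j)+r_jb^{\alpha\beta}\cdot Du_j+\frac{r_j^2}{E_j}\big(b^{\alpha\beta}\cdot D\ell_j+f^{\alpha\beta}-k\big)\Big\}=0,
\]
with the coefficients evaluated at $x_0+r_jx$. By \eqref{small}, \eqref{sector} and \eqref{a0}, we have $F_0[U]=0$ outside $\Sigma_0$. Since $U\in S$, it is a solution of $F_0=0$ in the sense of Definition \ref{def:sol}. So is $U(\cdot+e)$, for $e\in\Gamma$. By Step 1, $U(\cdot+e)-U\in S$. Thus $u$ is flat, and Theorem \ref{thm:rem} gives (D) near our point. This proves $(S_d)$.

\smallskip
\emph{Step 3. Assumption {\bf(B')}.}
By $(S_n)$ and Lemma \ref{lem:equiv}, $\mathcal N(F)$ is countable. It is relatively closed in $\Omega$ and has no isolated points, by Theorem \ref{thm:rem}. By Baire's theorem it is empty.
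\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\widetilde F$ be obtained from $F$ by dropping the zero order term and replacing $f^{\alpha\beta}$ with $f^{\alpha\beta}-c^{\alpha\beta}w$. It satisfies {\bf(A)} and {\bf(B')}, and $w$ is a supersolution of $\widetilde F=0$. Since $c^{\alpha\beta}\ge0$, $v$ is a subsolution of $\widetilde F=0$ in the open set $O:=\{v>w\}$. By Theorem \ref{thm:D}, $\Pu^+[v-w]\ge0$ in $O$. As $v=w$ on $\partial O$, the maximum principle shows that $O$ is empty.
\end{proof}

\subsection{The role of homogeneity}
By Theorem \ref{thm:main}, an isolated discontinuity is harmless for Isaacs equations with bounded data. This is false for general uniformly elliptic operators, which need not satisfy \eqref{hom}. Our example is built on a homogeneous saddle function of a known type, see \cite{HNY}.

\begin{prop}\label{prop:ex}
Let $n\ge4$. There is a uniformly elliptic operator $G(M,x)$, with $G(0,x)=0$ and locally Lipschitz in $x\in\overline B_1\setminus\{0\}$ uniformly in $M$, such that $G(D^2u,x)=0$ has two distinct solutions in $B_1$ with the same boundary values. They are solutions both in the sense of Definition \ref{def:sol}, with $\Sigma=\{0\}$, and in the $L^n$-viscosity sense.
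\end{prop}

\begin{proof}
Write $x=(\xi,\eta)\in\R^2\times\R^{n-2}$ and $q:=|\xi|^2-|\eta|^2$. Let
\[
u:=q\,|x|^{-7/4},\qquad v:=u+\delta\big(1-|x|^{1/2}\big),\qquad\delta>0 .
\]
If $e\in\R^2\times\{0\}$ is a unit vector orthogonal to $x$, then
\[
u_{ee}=|x|^{-7/4}\Big(2-\frac74\,\frac{q}{|x|^2}\Big)\ge\frac14|x|^{-7/4}.
\]
Similarly $u_{ee}\le-\frac14|x|^{-7/4}$ for a suitable unit vector $e\in\{0\}\times\R^{n-2}$. Moreover $|D^2u|\le C|x|^{-7/4}$. The eigenvalues of $D^2|x|^{1/2}$ are $-\frac14|x|^{-3/2}$ and $\frac12|x|^{-3/2}$.

Hence, for $\delta$ small and $0<|x|\le1$, each of the matrices $D^2u$, $D^2v$ and $D^2(u-v)$ has a positive and a negative eigenvalue comparable to its norm. If $\Lambda/\lambda$ is large, $\M^-$ is negative at these matrices and at their opposites. Define
\[
G(M,x):=\max\big\{\M^-(M-N):\ N\in\{0,D^2u(x),D^2v(x)\}\big\}.
\]
This operator has the stated properties, and it vanishes at $M=0$, $D^2u(x)$ and $D^2v(x)$. So $u$ and $v$ are classical solutions outside the origin, and they belong to $S$ there.

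Near the origin, both $u-u(0)$ and $v-v(0)$ take positive and negative values of order $|x|^{1/4}$. So neither can be touched at the origin by a function of class $C^{1/2}$, in particular by one of class $W^{2,n}$. Finally $u=v$ on $\partial B_1$, while $v(0)-u(0)=\delta$.
\end{proof}

\subsection{The model problems}\label{sec:models}
Here we apply the results above to the examples of Sections \ref{sec:game} and \ref{sec:check}. The operator \eqref{model} satisfies {\bf(A)} and {\bf(B)}, with $Z$ the union of the faces of the polyhedra.

\begin{proof}[Proof of Corollary \ref{cor:game}]
An $L^n$-viscosity solution exists by \cite{CKLS}, and it is unique by Remark \ref{rem:notions} and Theorem \ref{thm:main}.

The solutions $u_j$ of the problems for $F_j$ are uniformly bounded and satisfy \eqref{both} in $\Omega$ with common constants. So they are equicontinuous in $\overline\Omega$, by {\bf(E3)} and barriers at the boundary. Any uniform limit of a subsequence solves the equation away from the faces and satisfies \eqref{both}. It is therefore a solution in the sense of Definition \ref{def:sol}, and it equals $u$ by Theorem \ref{thm:main}.
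\end{proof}

The same proof gives Corollary \ref{cor:game} for every operator that satisfies {\bf(A)} and {\bf(B')}, with $\Sigma$ in place of the faces.

\begin{proof}[Proof of Corollary \ref{cor:hom}]
The cell problem is solvable for the mollified operators \cite{Ev}. The constants are bounded by the maximum principle, and the correctors, normalized to vanish at $0$, are bounded in $C^\kappa$ by the Krylov--Safonov estimates. Passing to the limit we get a solution $(\chi_M,k_M)$ of \eqref{cell}.

Let $(\chi_N,k_N)$ be any solution for the matrix $N$. Then $\frac12x\cdot Mx+\chi_M$ solves $F=k_M$, and $\frac12x\cdot Nx+\chi_N$ solves $F=k_N$. We apply Theorem \ref{thm:D} to this pair, noting that no gradient term is needed in \eqref{D} because $b\equiv0$. At a maximum point of $\chi_M-\chi_N$ we obtain
\[
k_M-k_N\le\M^+(M-N).
\]
This shows at once that $\overline F(M):=k_M$ is well defined and uniformly elliptic.

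The $u^\varepsilon$ are bounded and equicontinuous; let $u$ be a uniform limit of a subsequence. We use the perturbed test function method \cite{Ev}. Let $P$ be a quadratic polynomial with Hessian $M$, such that $u-P$ has a strict local maximum at an interior point. Then $z^\varepsilon:=u^\varepsilon-P-\varepsilon^2\chi_M(\cdot/\varepsilon)$ has a local maximum nearby, for small $\varepsilon$ in the subsequence. By Theorem \ref{thm:D}, $\M^+(D^2z^\varepsilon)\ge-\overline F(M)$, so $\overline F(M)\ge0$. Thus $u$ is a subsolution of the effective equation, and in the same way it is a supersolution. The effective Dirichlet problem has a unique solution \cite[Corollary 5.4]{CC}, so the whole family converges.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASS} S. N. Armstrong, B. Sirakov, C. K. Smart, \emph{Fundamental solutions of homogeneous fully nonlinear elliptic equations}, Comm. Pure Appl. Math. 64 (2011), 737--777.

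\bibitem{BC} G. Barles, E. Chasseigne, \emph{On Modern Approaches of Hamilton--Jacobi Equations and Control Problems with Discontinuities}, Birkh\"auser, 2024.

\bibitem{BP} R. F. Bass, \'E. Pardoux, \emph{Uniqueness for diffusions with piecewise constant coefficients}, Probab. Theory Related Fields 76 (1987), 557--572.

\bibitem{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{CC} L. A. Caffarelli, X. Cabr\'e, \emph{Fully Nonlinear Elliptic Equations}, Amer. Math. Soc., 1995.

\bibitem{CCKS} L. Caffarelli, M. G. Crandall, M. Kocan, A. \'Swi\k{e}ch, \emph{On viscosity solutions of fully nonlinear equations with measurable ingredients}, Comm. Pure Appl. Math. 49 (1996), 365--397.

\bibitem{CEF} M. C. Cerutti, L. Escauriaza, E. B. Fabes, \emph{Uniqueness for some diffusions with discontinuous coefficients}, Ann. Probab. 19 (1991), 525--537.

\bibitem{CIL} M. G. Crandall, H. Ishii, P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992), 1--67.

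\bibitem{CKLS} M. G. Crandall, M. Kocan, P.-L. Lions, A. \'Swi\k{e}ch, \emph{Existence results for boundary problems for uniformly elliptic and parabolic fully nonlinear equations}, Electron. J. Differential Equations (1999), no. 24.

\bibitem{vdD} L. van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge Univ. Press, 1998.

\bibitem{Ev} L. C. Evans, \emph{Periodic homogenisation of certain fully nonlinear partial differential equations}, Proc. Roy. Soc. Edinburgh Sect. A 120 (1992), 245--265.

\bibitem{FS} W. H. Fleming, P. E. Souganidis, \emph{On the existence of value functions of two-player, zero-sum stochastic differential games}, Indiana Univ. Math. J. 38 (1989), 293--314.

\bibitem{HNY} Q. Han, N. Nadirashvili, Y. Yuan, \emph{Linearity of homogeneous order-one solutions to elliptic equations in dimension three}, Comm. Pure Appl. Math. 56 (2003), 425--432.

\bibitem{JS} R. Jensen, A. \'Swi\k{e}ch, \emph{Uniqueness and existence of maximal and minimal solutions of fully nonlinear elliptic PDE}, Commun. Pure Appl. Anal. 4 (2005), 199--207.

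\bibitem{KS} S. Koike, A. \'Swi\k{e}ch, \emph{Weak Harnack inequality for fully nonlinear uniformly elliptic PDE with unbounded ingredients}, J. Math. Soc. Japan 61 (2009), 723--755.

\bibitem{Kov} J. Kovats, \emph{Value functions and the Dirichlet problem for Isaacs equation in a smooth domain}, Trans. Amer. Math. Soc. 361 (2009), 4045--4076.

\bibitem{Kry92} N. V. Krylov, \emph{On one-point weak uniqueness for elliptic equations}, Comm. Partial Differential Equations 17 (1992), 1759--1784.

\bibitem{Kry04} N. V. Krylov, \emph{On weak uniqueness for some diffusions with discontinuous coefficients}, Stochastic Process. Appl. 113 (2004), 37--64.

\bibitem{Kry18} N. V. Krylov, \emph{Sobolev and Viscosity Solutions for Fully Nonlinear Elliptic and Parabolic Equations}, Amer. Math. Soc., 2018.

\bibitem{Nad} N. Nadirashvili, \emph{Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 24 (1997), 537--549.

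\bibitem{Saf94} M. V. Safonov, \emph{On a weak uniqueness for some elliptic equations}, Comm. Partial Differential Equations 19 (1994), 943--957.

\bibitem{Saf99} M. V. Safonov, \emph{Nonuniqueness for second-order elliptic equations with measurable coefficients}, SIAM J. Math. Anal. 30 (1999), 879--895.

\bibitem{SS} I. Smears, E. S\"uli, \emph{Discontinuous Galerkin finite element approximation of Hamilton--Jacobi--Bellman equations with Cordes coefficients}, SIAM J. Numer. Anal. 52 (2014), 993--1016.

\bibitem{SCS} M. Soria-Carro, P. R. Stinga, \emph{Regularity of viscosity solutions to fully nonlinear elliptic transmission problems}, Adv. Math. 435 (2023), 109353.

\bibitem{ST} T. Sprekeler, H. V. Tran, \emph{Analytical and numerical periodic homogenization of Hamilton--Jacobi--Bellman and Isaacs equations in a $W^{2,p}$ Cordes framework}, arXiv:2610.17142 (2026).

\bibitem{Tru} N. S. Trudinger, \emph{Comparison principles and pointwise estimates for viscosity solutions of nonlinear elliptic equations}, Rev. Mat. Iberoamericana 4 (1988), 453--468.

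\end{thebibliography}

\end{document}
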